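\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\newenvironment{remark}{\begin{re}\em}{\end{re}}
\newenvironment{example}{\begin{exa}\em}{\end{exa}}

\newcommand\bC{\mathbb C}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\bP{\mathbb P}
\newcommand\bA{\mathbb A}
\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}
\newcommand\cT{\mathcal T}
\newcommand\cJ{\mathcal J}
\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}
\newcommand\ord{\operatorname{ord}}
\newcommand\eps{\varepsilon}
\newcommand\pf{\noindent{\bf Proof: }}
\newcommand\fin{\hfill$\square$\medskip}

\begin{document}

\title{ORBIFOLD MORDELL OVER FUNCTION FIELDS: UNIFORM BOUNDS}
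\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Over the function field $k_B$ of a complex projective curve $B$, the Mordell problem can be posed at three levels. One can ask that a non-isotrivial curve of genus $g\geq2$ have finitely many points (Manin, Grauert). One can ask that their number be bounded in terms of $g$, $g(B)$ and the number of singular fibres ([Cap02]). Finally, one can ask for a bound in which the singular fibres do not appear. This is the function field form of the uniformity which [CHM97] derives from Lang's conjectures.

In [Ca05, Th\'eor\`eme 3.8], Campana reached the first level for orbifold curves of general type with {\it non-classical} multiplicities. Outside a finite set $M\subset B$ containing the bad places, a point must meet the orbifold divisor to order {\it at least} $m_j$, and this condition cannot be removed by a covering. His proof does not bound the number of points ([Ca05, Remarque 3.9]). Kebekus, Pereira and Smeets [KPS19] extended the height bound and the finiteness to all characteristics, again for one orbifold at a time.

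We establish here the third level for all orbifold curves of general type (Theorem \ref{curves}). The number of non-constant orbifold points is bounded in terms of $g$, $g(B)$, the number of orbifold points of the fibre, and the number of places of {\it potentially good} reduction which have been put in $M$. The other places of $M$ may be arbitrarily numerous, although no condition is imposed above them.

The result extends to every dimension. On a smooth orbifold with ample canonical divisor, the non-constant orbifold points lie on a pluricanonical divisor whose degree is bounded in the same uniform way (Theorem \ref{alldim}). Both statements come from an inequality of $abc$ type with the optimal coefficient, with no additive constant, and with an exceptional set of uniformly bounded degree (Theorem \ref{ineq}).

We use the fibre powers of [CHM97]. They were applied to integral points, under the Lang--Vojta conjecture, in [Ab97], [AT16] and [ADT18], with a condition of stable integrality at the bad places. We apply Vojta's inequality, truncated at level one, to the $n$-th fibre power. The heights of the $n$ points add up, whereas a place of $M$ is counted only once. This is why no condition is needed at the bad places.

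Proofs of Vojta's conjecture have just been announced by Alp\"oge and a collaborator, and by OpenAI. We know them only through the accounts in [GHX26a], [GHX26b] and [Tu26]. According to these, OpenAI's text contains a geometric inequality obtained from logarithmic Witt jets. The case of Theorem \ref{curves} without orbifold divisor should follow from it by [CHM97]. We assume none of these announcements, and prove the inequality we need (Theorem \ref{vojta}) in \S\S\ref{trunc}--\ref{witt}. We claim no novelty for that tool. The idea of using Witt jets, and of averaging their weights along a flag, is OpenAI's (see [GHX26b, \S1.4]); for ordinary jets the averaging is due to Demailly [De11] and Cadorel [Cad19]. Our zero estimate follows the proof of Faltings' product theorem [Fa91], and the truncation adapts a construction of Vojta [Vo00].

The bounds obtained are not explicit, and number fields are not considered.

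\tableofcontents

\section{Orbifolds over a function field}

Throughout, $B$ is a smooth connected complex projective curve. For $f:B\to Y$ and a $\bQ$-line bundle $L$ on $Y$, we write $L\cdot f:=\deg f^*L$. We abbreviate ``simple normal crossings'' to snc.

\subsection{Smooth pairs and their places}

A {\it smooth pair} $(X_B/\Delta)$ consists of a smooth, projective, geometrically connected $k_B$-variety $X_B$ of dimension $r\geq1$ and a divisor $\Delta=\sum a_jD_j$, with $a_j\in\bQ\cap(0,1]$, such that $D:=\sum D_j$ is geometrically snc. It is an {\it orbifold} if $a_j=1-1/m_j$ with $m_j\in\{2,3,\dots,\infty\}$.

{\it We always assume that $K+\Delta$ is ample}, $K$ being the canonical divisor. For a curve this means general type. The {\it volume} is $(K+\Delta)^r$.

Choose a projective model $X\to B$, and keep the same letters for the closures of the divisors. A place $b\in B$ is {\it good} if, above a neighbourhood of $b$, the model is smooth, $D$ has relative normal crossings and $K+\Delta$ is relatively ample. It is {\it potentially good} if, after a finite base change, some model is good at a place above $b$.

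Let $M\subset B$ be any finite set outside which all places are good. We put
$$s(M):=\#\{b\in M:\ b\mbox{ is potentially good}\}.$$
For instance, $s(M)=0$ if $(X,D)\to B$ is a stable pointed curve and $M$ is the set of its singular fibres.

\subsection{Orbifold points}

Points of $X(k_B)$ are sections $P:B\to X$. We only consider those not contained in $D$. We call $P$ {\it constant} if the triples $(X_b,\Delta_b,P(b))$, for $b$ general, are all isomorphic. A non-isotrivial pair has no constant point.

\begin{definition} {\rm([Ca05])} For an orbifold, $(X/\Delta)(k_B,M)$ is the set of $P$ such that, for all $j$ and all $b\notin M$, the number $\ord_bP^*D_j$ is either $0$ or at least $m_j$. The subset of non-constant points is $(X/\Delta)(k_B,M)_{nc}$.
\end{definition}

For any smooth pair, we set
$$\delta_M(P):=\sum_{b\notin M,\ P(b)\in D}\max\{0,\ 1-\ord_bP^*(D-\Delta)\}.$$
This number vanishes for orbifold points. If $\Delta=D$, it counts without multiplicity the places outside $M$ where $P$ meets $D$.

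\subsection{Stable families and the height}\label{moduli}

We use three facts on stable pairs, only over reduced bases.

\medskip
\noindent{\bf F1.} Fix $r$, $v$ and rational numbers $a_1,\dots,a_t\in(0,1]$. The stable pairs $(X,\sum a_iD_i)$ of dimension $r$ and volume $v$, the $D_i$ being effective Weil divisors, form a proper Deligne--Mumford stack $\mathcal M$ with projective coarse space ([Ko23, Theorems 4.1 and 8.2], [KP17]). A smooth pair defines a $k_B$-point of $\mathcal M$, by grouping the components with equal coefficient.

\medskip
Let now $\pi:(\cX,\Delta)\to T$ be a stable family over a smooth projective variety, whose general fibre is a smooth pair. Put $L:=K_{\cX/T}+\Delta$.

\medskip
\noindent{\bf F2.} If $T\to\mathcal M$ is generically finite onto its image, $L$ is big ([PX17, Proposition 2.15]; see also [KP17]).

\medskip
\noindent{\bf F3.} Let $\partial T$ be an snc divisor on $T$, and $\cX^n$ the $n$-th fibre power over $T$, with projections $p_i$. Then $\cX^n$ is normal, and the pair $(\cX^n,\sum p_i^*\Delta+\pi^*\partial T)$ is log canonical, with log canonical divisor $\sum p_i^*L+\pi^*(K_T+\partial T)$. Indeed $\cX^n\to T$ is again a stable family, and [Ko23, 4.54--4.55] applies; see also [AT16].

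\medskip
By F1, a smooth pair acquires a unique stable model $(X',\Delta')$ after a finite base change $B'\to B$. The {\it height} of $P$ is
$$h(P):=\frac{(K_{X'/B'}+\Delta')\cdot P}{\deg(B'/B)}.$$
It does not depend on $B'$.

\section{Uniform version of orbifold Mordell}

\subsection{Orbifold curves}

\begin{theorem}\label{curves} For all integers $g,N,q,s\geq0$ there is a number $\nu(g,N,q,s)$ with the following property. Let $g(B)\leq q$, and let $(X_B/\Delta)$ be an orbifold curve of general type over $k_B$, with $X_B$ of genus $g$ and $D$ of degree $N$. If $s(M)\leq s$, then
$$\#(X/\Delta)(k_B,M)_{nc}\leq\nu(g,N,q,s).$$
\end{theorem}

\begin{remark} In [Ca05], constant points are discarded only when the orbifold is a product. This makes no difference. If an isotrivial orbifold curve is not a product, its constant points are fixed by a non-trivial automorphism of the fibre, coming from the monodromy. There are thus at most $2g+2$ of them.
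\end{remark}

\begin{remark} Neither $s$ nor $q$ can be omitted, and the genus of $B$ cannot be replaced by its gonality. Indeed, take the constant orbifold $\bP^1/(2,3,7)$ over $\bC(t)$, any finite set of non-constant sections, and the set $S$ of places where one of them meets $D$. They are all orbifold points for $M=S$. They also become orbifold points for $M=\emptyset$ on a cyclic cover of degree $7$ totally ramified above $S$.
\end{remark}

\begin{example} Let $c_1,\dots,c_5\in\bC[t]$ be distinct polynomials whose differences are not all constant. Suppose that no four of them take the same value at a point of $\bC$. Consider the $x\in\bC[t]$ such that every simple root of every $x-c_i$ is a root of $\prod_{j<l}(c_j-c_l)$. Their number is bounded by an absolute constant, whatever the degrees of the $c_i$. Indeed, some cross-ratio degenerates at each root of this product, so only the place $\infty$ can contribute to $s(M)$.
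\end{example}

\subsection{Higher dimension and the height inequality}

\begin{theorem}\label{alldim} Fix $r,v,q,s$ and a finite set of multiplicities. There is an integer $d>0$ with the following property. Let $g(B)\leq q$, and let $(X_B/\Delta)$ be an orbifold over $k_B$ of dimension $r$, with multiplicities in this set and $K+\Delta$ ample of volume $v$. If $s(M)\leq s$, then $(X/\Delta)(k_B,M)_{nc}$ is contained in a divisor of the linear system $|d(K+\Delta)|$ on $X_B$.
\end{theorem}

\begin{theorem}\label{ineq} Fix $r,v$ and a finite set of coefficients. There is $h_0>0$ and, for all $q$ and $0<\eta<1$, an integer $d>0$, with the following property. Let $g(B)\leq q$, let $(X_B/\Delta)$ be a smooth pair with these invariants, and let $M$ be as in \S1.1. Then each of the following sets is contained in a divisor of $|d(K+\Delta)|$:

1. the set of non-constant $P$ with $h(P)<h_0$;

2. the set of $P$ which violate the inequality
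$$(1-\eta)\,h(P)\leq\delta_M(P)+\eta\,s(M).$$
\end{theorem}

\begin{remark} The integer $d$ does not depend on $M$. Thus an orbifold curve of given type has a bounded number of orbifold points of height greater than $\eta\,s(M)$, however large $M$ is. The coefficient of $\delta_M$ is optimal: for $\bP^1$ with $\Delta=D=\{0,1,\infty\}$ and $M=\emptyset$, the points $t^e$ have $h=e$ and $\delta_M=e+2$.
\end{remark}

Let us first check that Theorem \ref{ineq} implies the other two. An orbifold point has $\delta_M(P)=0$. If we choose $\eta$ with $(1-\eta)h_0>\eta s$, every non-constant orbifold point lies in one of the two sets above. This gives Theorem \ref{alldim}.

For Theorem \ref{curves}, replace $m_j$ by $\min(m_j,7)$. This enlarges the set of orbifold points. It preserves general type, since $(2,3,7)$, $(2,2,2,3)$ and $(2,2,2,2,2)$ are of general type. For given $g$ and $N$ only finitely many volumes $v$ remain, and a divisor of $|d(K+\Delta)|$ has at most $dv$ points.

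\medskip
Theorem \ref{ineq} rests on the following form of Vojta's inequality, proved in \S\S\ref{trunc}--\ref{witt}. It matters that the term $2q$ does not depend on $Y$.

\begin{theorem}\label{vojta} Let $Y$ be a smooth complex projective variety, $D$ an snc divisor, $A$ an ample divisor, $\eps>0$ and $q\geq0$. There is a proper closed subset $Z\supset D$ of $Y$ such that every $f:B\to Y$ with $g(B)\leq q$ and $f(B)\not\subset Z$ satisfies
$$(K_Y+D)\cdot f\leq\#f^{-1}(D)+2q+\eps\,A\cdot f.$$
\end{theorem}

\subsection{Reduction to one family}

We prove Theorem \ref{ineq} for the pairs whose classifying point lies in a closed substack $\cT\subset\mathcal M$, by noetherian induction on $\cT$. We may assume that $\cT$ is integral, and it suffices to treat the classifying points lying in some dense open substack. The two assertions are handled by separate inductions, so that $h_0$ does not depend on $q$ or $\eta$. Smooth pairs form a constructible subset, so we may also assume that the general point of $\cT$ is a smooth pair.

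There are a smooth connected projective variety $T$ with an action of a finite group $G$, an invariant snc divisor $\partial T$ with complement $T^\circ$, and an equivariant stable family $\pi:(\cX,\Delta)\to T$, such that:
\begin{itemize}
\item the family identifies $[T^\circ/G]$ with a dense open substack $\cT^\circ$ of $\cT$;
\item above $T^\circ$, the map $\pi$ is smooth and $D$ is a relative snc divisor.
\end{itemize}
Indeed, $\cT$ has a finite cover by an integral scheme ([LM00, 16.6]), which is projective by F1. Over a small enough $\cT^\circ$ this cover is \'etale. It is dominated by a Galois cover $T^\circ\to\cT^\circ$ which splits the components of $D$. Take for $T$ an equivariant log resolution of the normalisation of $\cT$ in $T^\circ$. The stabilisers on $T^\circ$ are the automorphism groups of the fibres, so $G$ acts faithfully on $\cX$.

Consider a pair over $k_B$ with classifying point in $\cT^\circ$. Pulling back $T^\circ\to\cT^\circ$ gives a ramified $G$-cover $B'\to B$, possibly disconnected, and an equivariant map $\tau:B'\to T$. A point $P$ gives an equivariant lift $P':B'\to\cX$ of $\tau$. We compute degrees on $B'$ and divide them by $\#G$. Then $h(P)=L\cdot P$, where $L=K_{\cX/T}+\Delta$. If $P'$ is locally constant, then $P$ is constant and $h(P)=0$.

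Suppose that $\tau$ sends the points above $b\in B$ into $T^\circ$. Then $b$ is potentially good. If moreover $b\notin M$, the given model is stable near $b$ and is classified by a map to $\cT^\circ$. So $B'\to B$ is \'etale above $b$, and the model pulls back there to $\tau^*\cX$.

Fix an ample divisor $A$ on $\cX$. By F2, there is a $G$-invariant effective Cartier divisor $H\supset\pi^{-1}(\partial T)$ such that $G$ acts freely outside $H$, and such that some multiple of $L$ is equivalent to $A$ plus an effective divisor supported in $H$. Every degree along $P'$ is bounded in absolute value by a constant times $A\cdot P$. Hence there is $C\geq1$, depending only on the family, such that
\begin{equation}\label{C}
\begin{gathered}
A\cdot P\leq C\,h(P),\qquad h(P)\geq1/C,\\
\#\{b\in B:P(b)\in H\}-(K_T+\partial T)\cdot\tau\leq C\,h(P),
\end{gathered}
\end{equation}
whenever $P'$ is not locally constant and its image is not in $H$. Here ``$P(b)\in H$'' refers to the value of $P'$ at any point above $b$.

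\begin{lemma}\label{corr} Let $Z\subset\cX^n$ be a proper closed $G$-invariant subset. There is $d>0$ such that, for classifying points in a dense open substack of $\cT^\circ$, every $\Sigma\subset X(k_B)$ with $\Sigma^n\subset Z$ lies in a divisor of $|d(K+\Delta)|$.
\end{lemma}

\pf Since $L$ is relatively ample, over a dense open subset of $T^\circ$ the set $Z$ lies in the zero locus of a section of $d\sum p_i^*L$ which vanishes identically on no fibre. Put $V:=H^0(X_B,d(K+\Delta))$. We obtain a non-zero element of $V^{\otimes n}$ vanishing on $\Sigma^n$. It is first defined over an extension of $k_B$, but the conditions are linear over $k_B$, so there is one over $k_B$.

Take $j\geq1$ minimal such that some non-zero $w\in V^{\otimes j}$ vanishes on $\Sigma^j$. Suppose $j>1$, and write $w=\sum e_\alpha\otimes w_\alpha$ in a basis $(e_\alpha)$ of $V^{\otimes(j-1)}$. For $P\in\Sigma$, the tensor $\sum w_\alpha(P)e_\alpha$ vanishes on $\Sigma^{j-1}$, so it is zero. Thus all $w_\alpha$ vanish on $\Sigma$, contrary to minimality. Hence $j=1$.\fin

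With $n=1$ and $Z=H$, the lemma and (\ref{C}) prove assertion 1 of Theorem \ref{ineq}.

\subsection{Fibre powers}

We now prove assertion 2. Fix an integer $n$ with
\begin{equation}\label{n}
n\eta\geq2(2q+1)C.
\end{equation}
The group $G$ acts freely on the smooth variety
$$U:=\{(x_1,\dots,x_n)\in\cX^n:\ x_1\notin H,\ \ x_i\notin D\mbox{ for all }i\}.$$
Let $Y$ be a smooth projective compactification of $U/G$, with snc boundary $D_Y$, which maps to $\cX^n/G$. Let $\lambda:Y'\to Y$ be the normalisation of $Y$ in $U$, and $\mu:Y'\to\cX^n$ the resulting birational morphism. Since $\lambda$ is \'etale outside $D_Y$, we have $\lambda^*(K_Y+D_Y)=K_{Y'}+D_{Y'}$, where $D_{Y'}$ is the reduced complement of $U$. Write
\begin{equation}\label{R}
K_{Y'}+D_{Y'}=\mu^*\Big(\sum_ip_i^*L+\pi^*(K_T+\partial T)\Big)+R.
\end{equation}
The $\bQ$-Cartier divisor $R$ is supported in $D_{Y'}$, and its coefficients are log discrepancies of the pair in F3. So $R\geq0$. Above $T^\circ$, the pair $(\cX^n,\sum p_i^*D)$ is itself log canonical. Therefore
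\begin{equation}\label{R2}
R\geq\mu^*\sum_ip_i^*(D-\Delta)\qquad\mbox{above }T^\circ.
\end{equation}

Points $P_1,\dots,P_n$ whose tuple meets $U$ define a map $f:B\to Y$. Its source is $B$ itself, so the genus of $B'$ plays no role. Apply Theorem \ref{vojta} to $(Y,D_Y)$ with $\eps$ small, and use (\ref{C}) and the bigness of $\mu^*\sum p_i^*A$. We obtain a proper closed set $Z\subset\cX^n$ such that
\begin{equation}\label{V}
(K_Y+D_Y)\cdot f\leq\#f^{-1}(D_Y)+2q+\frac\eta2\sum_ih(P_i)
\end{equation}
for all tuples not contained in $Z$. We enlarge $Z$ so that it contains $\cX^n\setminus U$ and is invariant under $G$ and under permutations of the factors.

Let $B_1$ be the set of $b\notin M$ with $P_1(b)\notin H$. By (\ref{R}) and (\ref{R2}),
$$(K_Y+D_Y)\cdot f\geq\sum_ih(P_i)+(K_T+\partial T)\cdot\tau+\sum_{b\in B_1}\sum_i\ord_bP_i^*(D-\Delta).$$
A place of $M$ with $P_1(b)\notin H$ is potentially good. Hence
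$$\#f^{-1}(D_Y)\leq\#\{b:P_1(b)\in H\}+s(M)+\#\{b\in B_1:\ P_i(b)\in D\mbox{ for some }i\}.$$
At a place of the last set, $1-\sum_i\ord_bP_i^*(D-\Delta)$ is at most the contribution of $b$ to $\sum_i\delta_M(P_i)$.

Let $\Sigma$ be the set in assertion 2. Its elements have positive height. Suppose that some tuple in $\Sigma^n$ is not contained in $Z$. By symmetry we may assume that $P_1$ has the smallest height. The last two inequalities, with (\ref{V}) and (\ref{C}), give
$$\sum_i\big(h(P_i)-\delta_M(P_i)\big)\leq s(M)+(2q+1)C\,h(P_1)+\frac\eta2\sum_ih(P_i).$$
By the definition of $\Sigma$, the left side exceeds $\eta\sum_ih(P_i)+n\eta\,s(M)$. Thus
$$\frac{n\eta}2\,h(P_1)+n\eta\,s(M)<(2q+1)C\,h(P_1)+s(M),$$
which contradicts (\ref{n}). So $\Sigma^n\subset Z$, and Lemma \ref{corr} applies. This proves Theorem \ref{ineq}, granted Theorem \ref{vojta}.\fin

\section{Truncation at level one}\label{trunc}

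We reduce Theorem \ref{vojta} to the following statement, proved in \S\ref{witt}.

\begin{proposition}\label{core} Let $Y$ be a smooth complex projective variety, $E$ an snc divisor, $A$ an ample divisor and $\eps>0$. There are $c>0$ and a proper closed subset $Z\supset E$ such that every $f:B\to Y$ with $f(B)\not\subset Z$ satisfies
$$(K_Y+E)\cdot f\leq\eps\,A\cdot f\qquad\mbox{or}\qquad A\cdot f\leq c\,\big(2g(B)+\#f^{-1}(E)\big).$$
\end{proposition}

\subsection{Curves of bounded degree}\label{bounded}

For any $d_1$, Theorem \ref{vojta} holds for the maps with $A\cdot f\leq d_1$, by a classical argument. Constant maps satisfy it trivially. The others, of genus at most $q$ and with image not in $D$, form finitely many families $F:\mathcal B\to Y$. After stratifying, we may assume that $\mathcal B$ is a smooth family of curves over a smooth connected base, and that $\mathcal S:=F^{-1}(D)_{\rm red}$ is finite \'etale over this base.

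If $F$ is not dominant, put the closure of its image in $Z$. Otherwise, cut down the base so that $F$ becomes generically finite and stays dominant. Pull-back of logarithmic forms gives a non-zero map $F^*\cO(K_Y+D)\to\cO(K_{\mathcal B}+\mathcal S)$. On a general fibre this yields $(K_Y+D)\cdot f\leq2g(B)-2+\#f^{-1}(D)$. Both sides are constant on the original family.

\subsection{Curves of large degree}

Write $D=D_1+\dots+D_t$, and let $\sigma_j$ be the canonical section of $\cO(D_j)$. Choose an integer $l\geq1$ such that $\frac\eps2A-\frac1lD$ is nef. Let $\cE:=\{0,\dots,l\}^t\setminus\{0\}$, and let $\cE'$ be $\cE$ minus the $t$ unit vectors.

Introduce a variable $y_e$ for each $e\in\cE$. It takes values in the line bundle $\cO(D_j)$ if $e$ is the $j$-th unit vector, and in $\bA^1$ if $e\in\cE'$. Let $\varpi:V\to Y$ be defined by the equations
$$\sigma_j=\prod_{e\in\cE}y_e^{e_j},\qquad j=1,\dots,t.$$
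Near a point of $V$, the $j$-th equation can be solved for the local coordinate $\sigma_j$ if $\sigma_j$ vanishes there, and for the variable of the $j$-th unit vector otherwise. So $V$ is smooth, and the $y_e$ which vanish at a point are part of a coordinate system. The complement of $\Gamma:=\{\prod y_e=0\}$ is therefore dense. It is $V^\circ=(Y\setminus D)\times\mathbb G_m^{\cE'}$.

Let $\bar V$ be a smooth projective compactification with snc boundary $E$, on which $\varpi$ and the maps $y_e:V\to\bP^1$, $e\in\cE'$, extend. The closure $\bar\Gamma$ lies above $D$. The exterior product with the $dy_e/y_e$, $e\in\cE'$, shows that
\begin{equation}\label{KV}
K_{\bar V}+E+\bar\Gamma-\varpi^*(K_Y+D)
\end{equation}
is equivalent to an effective divisor disjoint from $V^\circ$.

Let $f:B\to Y$ have image not in $D$, with $g:=g(B)\leq q$. At each $b\in f^{-1}(D)$, write the vector $(\ord_bf^*D_j)_j$ as a sum of at most $1+(\ord_bf^*D)/l$ elements of $\cE$. This gives effective divisors $\Theta_e$ on $B$ with
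$$f^*D_j=\sum_ee_j\Theta_e,\qquad\sum_e\deg\Theta_e\leq\#f^{-1}(D)+\frac\eps2A\cdot f.$$
Choose $b_0\notin f^{-1}(D)$. For $e\in\cE'$, the system $|(\deg\Theta_e+2g)b_0-\Theta_e|$ has degree $2g$, so it has a member $\Theta_e'$ disjoint from $f^{-1}(D)$. Take for $y_e$ a function with divisor $\Theta_e+\Theta_e'-(\deg\Theta_e+2g)b_0$. The equations determine the remaining variables.

We obtain a lift $\tilde f:B\to\bar V$ of $f$. It meets $E$ only at $b_0$ and on the $\Theta_e'$, hence in at most $1+2q\,\#\cE$ places. It does not meet $\bar\Gamma$ at these places, so $\bar\Gamma\cdot\tilde f=\sum\deg\Theta_e$. By (\ref{KV}),
\begin{equation}\label{lift}
(K_Y+D)\cdot f\leq(K_{\bar V}+E)\cdot\tilde f+\#f^{-1}(D)+\frac\eps2A\cdot f.
\end{equation}

Take an ample divisor $\tilde A$ on $\bar V$ with $\tilde A-\varpi^*A$ nef. The divisor $\varpi^*A+\sum_{\cE'}y_e^*\cO(1)$ is big, and $\deg y_e\leq D\cdot f+2q$. Hence, for lifts not contained in some proper closed set $\tilde Z\subset\bar V$,
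$$A\cdot f\leq\tilde A\cdot\tilde f\leq C'(A\cdot f+q),$$
with a constant $C'$. Add to $\tilde Z$ the exceptional set of Proposition \ref{core} for $(\bar V,E,\tilde A)$ and $\eps/(4C')$.

The functions $y_e$, $e\in\cE'$, may be multiplied by arbitrary non-zero constants. So some lift is not contained in $\tilde Z$, unless $f(B)$ lies in the closure of
$$\{y\in Y\setminus D:\ \{y\}\times\mathbb G_m^{\cE'}\subset\tilde Z\},$$
which is a proper closed subset of $Y$. If $A\cdot f$ exceeds a suitable $d_1\geq q$, the second alternative of Proposition \ref{core} fails for such a lift. The first gives $(K_{\bar V}+E)\cdot\tilde f\leq\frac\eps2A\cdot f$. With (\ref{lift}) and \S\ref{bounded}, this proves Theorem \ref{vojta}.\fin

\section{Witt jets}\label{witt}

We prove Proposition \ref{core} by reduction modulo a large prime $p$. We construct an auxiliary function on a space of Witt jets, that is, a Greenberg transform ([Gr61], [Bu96]). It must vanish to high order at the jet of any curve violating both inequalities. A zero estimate then places all these curves in a hypersurface whose degree does not depend on $p$. In this section, $n:=\dim Y\geq1$.

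\subsection{Witt vectors}

Fix $k\geq1$. Put $\kappa:=\overline{\mathbb F}_p$, and let $\Lambda$ be its ring of Witt vectors of infinite length. For a $\kappa$-algebra $R$, let $W(R)$ be the $\Lambda$-algebra of Witt vectors $a=(a_0,\dots,a_k)$, and $[x]:=(x,0,\dots,0)$. We recall the following properties.

\medskip
\noindent{\bf W1.} Give $a_i$ and $b_i$ the {\it weight} $p^i$. Then $(a\pm b)_j$ is homogeneous of weight $p^j$, and $(ab)_j$ is homogeneous of weight $p^j$ in $a$ and in $b$ separately. One has $([x]a)_j=x^{p^j}a_j$. If $b_i=0$ for $i<j$, then $(a+b)_j=a_j+b_j$ and $(ab)_j=a_0^{p^j}b_j$.

\medskip
\noindent{\bf W2.} The kernel of $W(R)\to R$ has zero $(k+1)$-th power. So if $a_0$ is a unit,
$$a^{-1}=\sum_{i=0}^k[a_0]^{-i-1}([a_0]-a)^i.$$

\noindent{\bf W3.} Let $|\cdot|$ be a non-archimedean absolute value on a domain $R$, and $0<\rho\leq1$. Then $\|a\|_\rho:=\max_j\rho^j|a_j|^{1/p^j}$ is ultrametric and submultiplicative. The first property follows from W1. The second follows from the first, on writing $a=\sum p^j[a_j^{1/p^j}]$ over the perfect closure.

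\subsection{A zero estimate}

Consider the additive group $W^n$, with coordinates $x_{ij}$ of weight $p^j$, where $1\leq i\leq n$ and $0\leq j\leq k$. We call $j$ the {\it level}. Let $y$ be an $n$-tuple of Witt vectors with indeterminate components, weighted in the same way. For $S\in\kappa[x_{ij}]$, expand with Witt addition:
$$S(x+y)=\sum_\alpha(D_\alpha S)(x)\,y^\alpha,$$
where the $y^\alpha$ are the monomials in the $y_{ij}$. The {\it index} of $S$ at a point $x$ is the least weight of a $y^\alpha$ with $D_\alpha S(x)\neq0$.

\begin{lemma}\label{zero} Given $n,k$ and $C\geq1$, there are $p_0$ and $d_0$ with the following property. Let $p>p_0$ and $w>0$, and let $S\neq0$ have weight at most $w$. Then a non-zero polynomial in $\kappa[x_{10},\dots,x_{n0}]$, of degree at most $d_0$, vanishes at every point, over any extension of $\kappa$, where $S$ has index at least $w/C$.
\end{lemma}

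\pf Put $N:=n(k+1)$, $\theta:=w/(C(N+1))$ and $p_0:=N!\,(C(N+1))^N$. Let $I_t$ be the ideal generated by the $D_\alpha S$ with $y^\alpha$ of weight $<t\theta$. These generators have weight at most $w$. Its zero set $Z_t$ is the locus of index $\geq t\theta$, and $Z_1\neq W^n$.

Through a point of $Z_{N+1}$ passes a decreasing chain of irreducible components of $Z_1,\dots,Z_{N+1}$. Two consecutive ones coincide. It is therefore enough to consider the components $Z$ of some $Z_t$, $t\leq N$, which lie in $Z_{t+1}$. By associativity and W1, the operator $D_\alpha$ lowers the index by at most the weight of $y^\alpha$. So the generators of $I_t$ have index at least $\theta$ along $Z$. Let $c$ be the codimension of $Z$, and $\ell(Z)$ the length of $\cO/I_t$ at its generic point.

\medskip
{\it Lower bound for $\ell(Z)$.} Let $\partial_{ij}$ be the invariant vector field equal to $\partial/\partial x_{ij}$ at the origin. At a general point $z\in Z$, let $t_j$ be the dimension of the intersection of $T_zZ$ with the span of the fields of level $<j$. Starting from level $0$, choose a set $\mathcal A$ of $c$ of these fields giving a basis of the normal space, with exactly $nj-t_j$ elements of level $<j$ for each $j$. Let $\Pi_{\mathcal A}$ be the product of their weights.

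The slice $y\mapsto z+y$, where only the components of $y$ indexed by $\mathcal A$ vary, is transverse to $Z$. Near $z$, the sheaf $\cO/I_t$ is a successive extension of $\ell(Z)$ copies of $\cO_Z$. Its restriction to the slice thus has length at most $\ell(Z)$ at $z$. On the slice, $I_t$ lies in the ideal of monomials of weight $\geq\theta$. Counting the other monomials gives
$$\ell(Z)\geq\theta^c/(c!\,\Pi_{\mathcal A}).$$

{\it Upper bound.} Let $z_j$ be the dimension of the projection of $Z$ to the levels $<j$. This projection is a group homomorphism whose differential is injective on the span of the fields of level $<j$. Hence $t_j\leq z_j$.

Starting from level $0$, choose a transcendence basis of $\kappa(Z)$ among the coordinates, with $z_j$ elements of level $<j$ for each $j$. Let $\delta(Z)$ be the degree of $\kappa(Z)$ over the field it generates. The set $\mathcal B$ of the other $c$ coordinates has $nj-z_j$ elements of level $<j$, so
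$$\Pi_{\mathcal B}/\Pi_{\mathcal A}=p^{e(Z)},\qquad e(Z):=\sum_{j=1}^k(z_j-t_j)\geq0.$$
Fix $t$ and $\mathcal B$. The $Z$ for which $\mathcal B$ is a possible choice give isolated zeros of $I_t$ in the affine space with coordinates $\mathcal B$, over the field of the other coordinates. Substitute for each variable of weight $p^j$ the $p^j$-th power of a new variable. This is finite flat of degree $\Pi_{\mathcal B}$, and the equations now have degree at most $w$. B\'ezout's inequality for isolated zeros gives $\sum_Z\ell(Z)\delta(Z)\leq w^c/\Pi_{\mathcal B}$. With the lower bound,
\begin{equation}\label{bez}
\sum_Zp^{e(Z)}\delta(Z)\leq c!\,(w/\theta)^c\leq p_0.
\end{equation}
In particular there are at most $N2^Np_0$ varieties $Z$. Since $p>p_0$, each has $e(Z)=0$, hence $t_1=z_1$.

\medskip
{\it Conclusion.} On the Witt group, $\partial_{ij}^p=\partial_{i,j+1}$ for $j<k$. Indeed, the dual invariant forms are $\omega_{ij}=\sum_{l\leq j}x_{il}^{p^{j-l}-1}dx_{il}$, as one sees by differentiating the ghost components, and the Cartier operator sends $\omega_{ij}$ to $\omega_{i,j-1}$ and $\omega_{i0}$ to $0$.

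If $z_1=n$, then $t_1=n$, so all $\partial_{i0}$ preserve the ideal of $Z$. So do their iterated $p$-th powers, and $Z=W^n$, which is false. Hence the projection $Z'$ of $Z$ to level $0$ is not dense.

Any transcendence basis of $\kappa(Z')$ among the $x_{i0}$ extends to a basis as above. By (\ref{bez}), $\kappa(Z')$ has degree at most $p_0$ over the field it generates. Add one more $x_{i0}$ to such a basis, and take the irreducible relation between these coordinates. If a variable occurs in it, the others form a transcendence basis, so its degree in that variable is at most $p_0$. The product of these relations, over all $Z$, has degree at most $d_0:=nN2^Np_0^2$.\fin

\subsection{The sheaf of jet functions}\label{sheaf}

Let $Y$ be smooth and projective over $\Lambda$, with connected special fibre $Y_0$ and a relative snc divisor $E$. A bar denotes reduction modulo $p$. A {\it chart} is an affine open set $U$ with \'etale coordinates $u_1,\dots,u_n$ such that $E\cap U=\{u_1\cdots u_n=0\}$, each $u_i$ being a unit or an equation of a component of $E$. Put
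$$\cJ(U):=\cO(U_0)[v_{ij}:\ 1\leq i\leq n,\ 1\leq j\leq k],\qquad\deg v_{ij}:=jp^j.$$
This {\it degree} differs from the weight used above. Call $a\in W(\cJ(U))$ {\it admissible} if $\deg a_j\leq jp^j$ for all $j$. By W3, applied to $|\cdot|=\exp(\deg)$ and $\rho=\exp(-1)$, admissible vectors form a ring. It maps onto $\cO(U_0)$ with nilpotent kernel. Since the coordinates are \'etale, there is a unique $\Lambda$-homomorphism
$$\phi:\cO(U)\to W(\cJ(U)),\qquad\phi(w)_0=\bar w,\qquad\phi(u_i)=[\bar u_i]\,(1,v_{i1},\dots,v_{ik}),$$
and its values are admissible.

Outside $E$, the ring $\cJ(U)$ represents $\Lambda$-homomorphisms $\cO(U)\to W(R)$, again by \'etaleness. This identifies the rings of different charts outside $E$. Taylor's formula and W1 give, for $j\geq1$,
\begin{equation}\label{linear}
\phi(w)_j=\sum_i\Big(\overline{u_i\,\partial w/\partial u_i}\Big)^{p^j}v_{ij}+(\mbox{a polynomial in the variables of level}<j).
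\end{equation}
A coordinate $u_i'$ of another chart is locally a unit, or a unit times some $u_l$. By W2, $\phi(u_i')/[\bar u_i']$ is admissible. So $v_{ij}'$ is a polynomial in the $v$ with regular coefficients, of degree at most $jp^j$.

The polynomials of degree $\leq m$ therefore form a vector bundle $\cJ_m$ on $Y_0$. Order the monomials lexicographically by their numbers of factors of level $k,k-1,\dots,1$. By (\ref{linear}), this filters $\cJ_m$ with quotients
\begin{equation}\label{graded}
\bigotimes_{j=1}^k{\rm Sym}^{l_j}\big({\rm Fr}^{j*}\Omega^1_{Y_0}(\log E)\big),\qquad\sum_jjp^jl_j\leq m,
\end{equation}
where ${\rm Fr}$ is the absolute Frobenius.

\subsection{The auxiliary function}\label{aux}

Return to the data of Proposition \ref{core}. We may assume that $A$ is very ample and $\eps\leq1$. We make the following choices over $\bC$.

\medskip
(a) A birational morphism $\beta:Y'\to Y$, with $Y'$ smooth and projective, such that $\beta^*\Omega^1_Y(\log E)$ has a filtration with line bundle quotients $L_1,\dots,L_n$. A very ample divisor $A'$ on $Y'$ with all $A'\pm L_i$ very ample, a smooth member $H\in|A'|$, and an integer $l_0>0$ with $l_0\beta^*A-A'$ effective.

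(b) A finite linear projection $Y\to\bP^n$, with affine coordinates $x_1,\dots,x_n$. A polynomial $g_0(x)\neq0$ such that the inverse image $Y^*$ of $\{g_0\neq0\}\subset\bA^n$ is \'etale over $\bA^n$ and disjoint from $E$. On $Y^*$ we trivialise $K_Y+E$ by $dx_1\wedge\dots\wedge dx_n$, and $A$ by the hyperplane at infinity.

(c) A finite cover by charts, and an effective divisor $\Xi$ supported outside $Y^*$. We take $\Xi$ large enough to bound the zeros and poles of the two trivialisations, the poles of the $x_i$, and, in each chart, the poles of the $\partial\log u_i/\partial x_l$.

\medskip
We spread out these data over a finitely generated ring, preserving all the stated properties, and specialise to $\Lambda$; see \S\ref{end}. A {\it constant} depends only on the data over $\bC$ and on $\eps$. It depends neither on $p$ nor on the specialisation.

\begin{lemma}\label{section} There are constants $k\geq1$ and $0<\mu\leq1$ such that, for each specialisation and all large $m$, the bundle $\cJ_m\otimes\cL$ has a non-zero section. Here
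$$\cL=\cO\big(a'A-a(K_{Y_0}+E)\big),\qquad a=\lfloor\mu m\rfloor,$$
for some integer $a'$ with $0\leq a'\leq\eps a/2$.
\end{lemma}

\pf The function $\chi_1:=h^0-h^1$ is superadditive in short exact sequences. On $Y_0'$, let $N=bA'+\sum\gamma_iL_i$ and $l=\sum|\gamma_i|$, with $\gamma_i\in\bZ$. Then $N+lA'-bA'$ is globally generated. By Fujita's vanishing theorem [Fu83], for $b$ large independently of $\gamma$,
$$\chi_1(N+lA')=h^0(N+lA')\geq b^n/n!.$$
Restriction to $H$ gives $\chi_1(N+(i-1)A')\geq\chi_1(N+iA')-h^0(H,N+iA')$. For $i\leq l$, the last term is at most $h^0(H,(b+2l)A')$. Hence
\begin{equation}\label{morse}
\chi_1(N)\geq b^n/n!-C_0\,l\,(b+2l)^{n-1},
\end{equation}
where $C_0$ depends only on $n$ and $(A')^n$.

By (\ref{graded}), $\beta^*\cJ_m$ is filtered by line bundles $\sum\alpha_iL_i$. There is one for each monomial $\prod v_{ij}^{e_{ij}}$ of degree $\leq m$, with $\alpha_i=\sum_jp^je_{ij}$. As $m\to\infty$, the vectors $\xi=(jp^je_{ij}/m)$ become equidistributed in the simplex $\{\xi\geq0,\ \sum\xi_{ij}\leq1\}\subset\mathbb R^{nk}$. Put
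$$\mu:=\frac1{nk+1}\sum_{j=1}^k\frac1j,\qquad\zeta_i:=\frac1\mu\sum_{j=1}^k\frac{\xi_{ij}}j,$$
so that $\alpha_i=\mu m\zeta_i$.

For the uniform measure on the simplex, the $\xi_{ij}$ have mean $1/(nk+1)$, are negatively correlated, and have $t$-th moment at most $t!/(nk+1)^t$. So $\zeta_i$ has mean $1$, variance $O((\log k)^{-2})$, and $t$-th moment at most $t!$. Consequently $\zeta:=\sum_i|\zeta_i-1|$ tends to $0$ in every $L^t$ as $k\to\infty$.

Let $\eps':=\eps/(2l_0)$ and $b:=\lfloor\eps'a\rfloor$. Twist $\beta^*\cJ_m$ by $bA'-a\sum L_i$, and apply (\ref{morse}) with $\gamma_i=\alpha_i-a$. As $m\to\infty$, the average over the monomials of the right side, divided by $a^n$, tends to
$$\eps'^n/n!-C_0\,\mathbb E\big[\zeta(\eps'+2\zeta)^{n-1}\big].$$
This does not involve $p$, and it is positive for $k$ large. The twisted bundle then has a non-zero section. Multiply it by a non-zero section of $b(l_0\beta^*A-A')$, and push it down to $Y_0$. This gives the lemma with $a'=bl_0$.\fin

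Fix such a section $\sigma$. Put $x_{ij}:=\phi(x_i)_j$. Since the $x_i$ are \'etale coordinates on $Y^*$, the ring of jet functions there is $\cO(Y_0^*)[x_{ij}:j\geq1]$. Using the trivialisations (b), we regard $\sigma$ as an element of this ring.

\begin{lemma}\label{norm} In this ring, $\sigma$ divides a non-zero polynomial $S\in\kappa[x_{ij}:0\leq j\leq k]$ of weight at most $C_1m$, where $C_1$ is a constant.
\end{lemma}

\pf Work in a chart, with a local equation $\gamma$ of $\Xi$. Apply W2 to $\phi(x_i)=\phi(\gamma x_i)\phi(\gamma)^{-1}$. It shows that $x_{ij}$ is a polynomial in the $v$ of degree $\leq jp^j$, whose coefficients have poles bounded by $(k+1)p^j\Xi$.

Solve (\ref{linear}), written for the $x_i$, for the variables $v$ of level $j$. The inverse matrix has poles bounded by $p^j\Xi$. By induction on $j$, the variable $v_{ij}$ is a polynomial in the $x_{i'j'}$, $j'\geq1$, with poles bounded by $j(k+2)\cdot jp^j\,\Xi$. It has degree at most $jp^j$, if $x_{i'j'}$ is given the degree $j'p^{j'}$.

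Thus $\sigma$ has degree at most $m$ in these variables, and its coefficients have poles bounded by $(k(k+2)+2)m\,\Xi$. Multiply it by $\bar g_0^{\,c_1m}$, for a suitable constant $c_1$. The coefficients become regular above $\bA^n$, with poles of order $O(m)$ at infinity. Take for $S$ the norm under the finite flat map $Y_0\to\bP^n$, whose degree is the constant $A^n$. The divisibility follows from the Cayley--Hamilton theorem.\fin

\subsection{The jet of a curve}

In this subsection, $B$ is a smooth projective curve of genus $g\leq p$ over $\Lambda$, and $\Sigma\subset B$ is a union of disjoint sections. We are given $f:B\to Y$ such that $f^{-1}(E)\subset\Sigma$ and $f(B_0)$ meets $Y_0^*$.

Put $F:=\kappa(B_0)$, let $o$ be the generic point of $B_0$, and let $q_0:=2g+\#\Sigma$. Choose an effective divisor $Q$ of degree $q_0$ on $B_0$. For a closed point $b\in B_0$, put $|\cdot|_b:=\exp(-\ord_b)$ and $\rho_b:=\exp(-\ord_bQ)$. Write $\|\cdot\|_b$ for the corresponding norm of W3.

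\begin{lemma}\label{frob} There is a $\Lambda$-homomorphism $\psi:\cO_{B,o}\to W(F)$, lifting the reduction map, such that $\|\psi(w)\|_b\leq1$ for all $b$ and all $w\in\cO_{B,b}$. Moreover $\|\psi(w)/[\bar w]\|_b\leq1$ if $w$ is invertible outside $\Sigma$ near $b$.
\end{lemma}

\pf Apply \S\ref{sheaf} to $(B,\Sigma)$. To give $\psi$ is to give values $v_1,\dots,v_k\in F$ in each chart, compatibly with the changes of chart. We require $v_j$ to have poles bounded by $jp^jQ$ on its chart. The changes of chart preserve these conditions, since they do not raise degrees.

Suppose the levels $<j$ chosen. By (\ref{linear}), the local choices at level $j$ form a torsor under the $p^j$-th power of $T_{B_0}(-\Sigma+jQ)$. This power has degree at least $2p^j>2g-2$, so the torsor has a global section. The two estimates follow from admissibility.\fin

The homomorphism $P:=\psi\circ f^*:\cO_{Y,f(o)}\to W(F)$ is a jet above $f(o)$. Its coordinates form a point $x(P)\in W(F)^n$.

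\begin{lemma}\label{index} The index $\iota$ of $S$ at $x(P)$ satisfies
$$0\leq\cL\cdot f+mq_0+\iota\,\big(kq_0+(k+1)\,\Xi\cdot f\big).$$
\end{lemma}

\pf Let $y_1,\dots,y_n$ be indeterminate Witt vectors. Taylor's formula, with divided derivatives in the coordinates $x$, defines a homomorphism
$$P_y:\cO_{Y,f(o)}\to W(F[[y_{ij}]]),\qquad P_y(w):=\sum_{\alpha\in\mathbb N^n}P(\partial_x^{[\alpha]}w)\,y_1^{\alpha_1}\cdots y_n^{\alpha_n}.$$
The series converges by W1, and $x(P_y)=x(P)+y$. So $\sigma(P_y)$ divides the non-zero polynomial $S(x(P)+y)$. Its initial form, that is, its part of lowest weight, therefore has weight at most $\iota$. Let $c\in F$ be a non-zero coefficient of this form. We estimate $|c|_b$ at each place $b$.

Take a chart containing $f(b)$, and a local equation $\gamma$ of $\Xi$ at $f(b)$. Write $\sigma=\lambda_b\sigma_b$. Here $\sigma_b$ is a local section of $\cJ_m$, and $\lambda_b$ is the ratio of a local generator of $\cL$ to its trivialisation on $Y_0^*$. Evaluating functions along $f$, we have
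$$\sum_b\log|\lambda_b|_b=\cL\cdot f,\qquad\sum_b-\log|\bar\gamma|_b=\Xi\cdot f.$$

Let $z_1,\dots,z_n$ be new indeterminate Witt vectors. Taylor's formula in the coordinates $u$ defines a deformation $P_z'$ of $P$ with $P_z'(u_i)=P(u_i)(1+z_i)$. At $P_z'$, the coefficients of $\sigma_b$ take values in $\cO_{B_0,b}[[z_{i0}]]$. The $v_{ij}$ take as values the components of
$$\frac{P(u_i)}{[P(u_i)_0]}\cdot\frac{1+z_i}{[1+z_{i0}]}.$$
By Lemma \ref{frob}, and W3 for the Gauss norm, this vector has norm at most $1$. Since $\sigma_b$ has degree at most $m$, all coefficients of the series $\sigma_b(P_z')$ have absolute value at most $\rho_b^{-m}$.

By \'etaleness, $P_y$ is obtained from $P_z'$ by substituting $z_i=P_y(u_i)/P(u_i)-1$. By W1, the component $z_{ij}$ then agrees, up to terms of weight $>p^j$, with the $j$-th component of
$$z_i^{\rm lin}:=\sum_lP(\partial\log u_i/\partial x_l)\,y_l.$$
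The matrix here is invertible over $W(F)$. So $z\mapsto z^{\rm lin}$ induces an isomorphism of polynomial rings graded by the weight. The initial form of $\sigma(P_y)$ is therefore $\lambda_b$ times the initial form of $\sigma_b(P_z')$, evaluated at $z^{\rm lin}$.

The functions $\gamma\,\partial\log u_i/\partial x_l$ are regular at $f(b)$. By Lemma \ref{frob} and W2, the entries of the matrix have norm at most $|\bar\gamma|_b^{-k-1}$. Hence the coefficients of $z_{ij}^{\rm lin}$ are bounded by $(\rho_b^{-k}|\bar\gamma|_b^{-k-1})^{p^j}$. Altogether,
$$|c|_b\leq|\lambda_b|_b\;\rho_b^{-m}\,\big(\rho_b^{-k}|\bar\gamma|_b^{-k-1}\big)^\iota.$$
The product formula $\sum_b\log|c|_b=0$ gives the lemma.\fin

\subsection{End of the proof}\label{end}

Put $c:=8/(\eps\mu)$. Call a complex curve $f:B\to Y$ {\it exceptional} if it meets $Y^*$ and violates both inequalities of Proposition \ref{core}. We must show that the exceptional curves are not Zariski dense.

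Suppose that such a curve has been specialised to $\Lambda$ as in the last subsection, with $\Sigma=f^{-1}(E)_{\rm red}$. For $m$ large we have $a\geq\mu m/2$, so
$$\cL\cdot f\leq-\frac{\eps\mu}4\,m\,A\cdot f,\qquad q_0\leq\frac{\eps\mu}8\,A\cdot f.$$
Moreover $\Xi\cdot f$ is at most a constant times $A\cdot f$, and $A\cdot f>0$. By Lemma \ref{index}, $S$ has index at least $\theta m$ at $x(P)$, for a constant $\theta>0$ independent of the curve. Let $p_0$ and $d_0$ be given by Lemma \ref{zero} for $C=\max(1,C_1/\theta)$. They are constants too.

Assume that the exceptional curves are dense. We can then choose finitely many of them, and finitely many points on them mapping into $Y^*$, whose images in $\bA^n$ lie on no hypersurface of degree $\leq d_0$. This is expressed by the non-vanishing of a determinant.

Spread out the data of \S\ref{aux}, these curves, the points of their divisors $f^*E$, and the chosen points, over a finitely generated subring $R\subset\bC$. After localising $R$, all the properties used above hold over $R$, the determinant is a unit, and $R$ is smooth over $\bZ$. For every large prime $p$ there is a homomorphism $R\to\overline{\mathbb F}_p$. By smoothness, it lifts to $R\to\Lambda$. Take $p$ greater than $p_0$ and than the genera of the chosen curves, and then take $m$ large.

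Lemma \ref{zero}, applied to $S$ with $w=C_1m$, gives a non-zero polynomial of degree at most $d_0$ on $\bA^n_\kappa$. It vanishes at the level $0$ part of each $x(P)$, which is the image of the generic point of the reduced curve. It therefore vanishes at the reductions of all the chosen points. This contradicts the invertibility of the determinant.

Proposition \ref{core} is proved, and with it Theorems \ref{vojta}, \ref{ineq}, \ref{alldim} and \ref{curves}.\fin

\section{Bibliography}

\begingroup\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[Ab97] D. Abramovich. Uniformity of stably integral points on elliptic curves. Invent. Math. 127 (1997), 307--317.

[ADT18] K. Ascher, K. DeVleming, A. Turchet. Hyperbolicity and uniformity of varieties of log general type. arXiv:1807.05946.

[AT16] K. Ascher, A. Turchet. A fibered power theorem for pairs of log general type. Algebra Number Theory 10 (2016), 1581--1600.

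[Bu96] A. Buium. Geometry of $p$-jets. Duke Math. J. 82 (1996), 349--367.

[Cad19] B. Cadorel. Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials. Preprint (2019).

[Ca05] F. Campana. Fibres multiples sur les surfaces: aspects g\'eom\'etriques, hyperboliques et arithm\'etiques. Manuscripta Math. 117 (2005), 429--461. We use the numbering of arXiv:math/0410469.

[Cap02] L. Caporaso. On certain uniformity properties of curves over function fields. Compositio Math. 130 (2002), 1--19.

[CHM97] L. Caporaso, J. Harris, B. Mazur. Uniformity of rational points. J. Amer. Math. Soc. 10 (1997), 1--35.

[De11] J.-P. Demailly. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. Pure Appl. Math. Q. 7 (2011), 1165--1207.

[Fa91] G. Faltings. Diophantine approximation on abelian varieties. Ann. of Math. 133 (1991), 549--576.

[Fu83] T. Fujita. Vanishing theorems for semipositive line bundles. Lecture Notes in Math. 1016 (1983), 519--528.

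[Gr61] M. Greenberg. Schemata over local rings. Ann. of Math. 73 (1961), 624--648.

[GHX26a] B. Guo, L. Hou, S.-Y. Xie. Entire curves on surfaces of log general type. arXiv:2612.24584.

[GHX26b] B. Guo, L. Hou, S.-Y. Xie. A sharp second main theorem for entire curves on surfaces. arXiv:2612.40979.

[KPS19] S. Kebekus, J. V. Pereira, A. Smeets. Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell. arXiv:1905.02795.

[Ko23] J. Koll\'ar. Families of varieties of general type. Cambridge Tracts in Math. 231 (2023).

[KP17] S. Kov\'acs, Zs. Patakfalvi. Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension. J. Amer. Math. Soc. 30 (2017), 959--1021.

[LM00] G. Laumon, L. Moret-Bailly. Champs alg\'ebriques. Springer (2000).

[PX17] Zs. Patakfalvi, C. Xu. Ampleness of the CM line bundle on the moduli space of canonically polarized varieties. Algebr. Geom. 4 (2017), 29--39.

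[Tu26] G. C. Turcas. On Serre's uniformity question and the Bombieri--Lang conjecture. arXiv:2612.13015.

[Vo00] P. Vojta. On the $abc$ conjecture and diophantine approximation by rational points. Amer. J. Math. 122 (2000), 843--872.

\endgroup

\end{document}
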